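\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}
\begin{center}
{\Large\bf Ultra-Log-Concavity of Characteristic Polynomials\\[4pt]
and Mean Conic Intrinsic Volumes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip3mm

\begin{abstract}
Let $M$ be a simple matroid of rank $r$ on $m$ elements, with characteristic
polynomial $\sum_k(-1)^kw_kt^{r-k}$. We prove that $w_0,\ldots,w_r$ is
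ultra-log-concave of order $m$, and more precisely that
\[
 k\,\frac{w_k}{w_{k-1}}\ \ge\ (k+1)\,\frac{w_{k+1}}{w_k}+1,
 \qquad 1\le k\le r-1,
\]
with equality exactly when $M$ has no circuit of size at most $k+2$. This is a
sharp form of the theorem of Adiprasito, Huh and Katz. The same inequalities
hold for the coefficients in $x$ of the Tutte polynomial $T_M(1+x,y)$ for every
$y\in[0,1]$; at $y=1$ they refine the strongest form of Mason's conjecture.
It follows that ultra-log-concavity of conic intrinsic volumes, which can fail
for a single cone, holds on average over the polar chambers of every real
hyperplane arrangement. The proof is elementary and applies the Bochner method
twice on lattices of flats.
\end{abstract}

\section{Introduction}

Every closed convex cone $C\subseteq\R^n$ has conic intrinsic volumes
$v_0(C),\ldots,v_n(C)$, which are nonnegative and add up to one. Their mean
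$\sum_k kv_k(C)$, the statistical dimension, locates the phase transitions of
random convex programs \cite{ALMT,McCoyTropp}. Fu and Wang \cite{FuWang} proved
Amelunxen's conjecture that this sequence is log-concave, and Kabluchko
\c{}\cite{Kabluchko} has since used their theorem to obtain a local limit theorem.
Fu and Wang also considered the stronger property
\begin{equation}\label{eq:ulc}
 a_k^2\ge\Bigl(1+\frac1k\Bigr)\Bigl(1+\frac1{m-k}\Bigr)a_{k-1}a_{k+1},
\end{equation}
called ultra-log-concavity of order $m$. They showed that a circular cone in
$\R^4$, and every polyhedral cone close to it, violates \eqref{eq:ulc} even in
its weakest form $m=\infty$.

Conic intrinsic volumes are tied to an older log-concavity problem. Let
$\mathcal A$ be a finite arrangement of linear hyperplanes in $\R^n$, and let
$\chi_M(t)=\sum_k(-1)^kw_kt^{r-k}$ be the characteristic polynomial of its
matroid. Klivans and Swartz \cite{KlivansSwartz} proved that
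\begin{equation}\label{eq:KS}
 \sum_{C}v_k(C^\circ)=\sum_C v_{n-k}(C)=w_k,
\end{equation}
where $C$ runs over the closed chambers and $C^\circ$ is the polar cone; see
also \cite{AmelunxenLotz}. Log-concavity of $(w_k)$ was conjectured by Hoggar
for graphs and by Heron, Rota and Welsh for matroids, in the case of Heron in the
weaker form of unimodality. It was proved by Huh \cite{Huh} in characteristic
zero, by Huh and Katz \cite{HuhKatz} over every field, and by Adiprasito, Huh and
Katz \cite{AHK} for all matroids. Br\"and\'en and Leake \cite{BrandenLeake} gave
a short proof. Ardila, Denham and Huh \cite{ADH} proved that the associated
$h$-vector is log-concave, and related results for the Tutte polynomial appear
in \cite{BEST}. Log-concavity of the $h$-vector does not by itself give the
factor $1+1/k$ in \eqref{eq:ulc}, as a geometric $h$-vector with a large ratio
shows.

For the numbers $I_k$ of independent sets of a matroid, the sharp constant is
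known. Mason \cite{Mason} conjectured that they satisfy \eqref{eq:ulc}, where $m$
is the number of elements. Huh, Schr\"oter and Wang \cite{HSW} proved the form
$m=\infty$. The full conjecture was proved by Anari, Liu, Oveis Gharan and
Vinzant \cite{ALOV} and by Br\"and\'en and Huh \cite{BrandenHuh}, and refined by
Chan and Pak \cite{ChanPak}. These proofs rely on the exchange axiom. The numbers
$w_k$ count the faces of the broken circuit complex, where that axiom fails; some
resulting obstructions are described in \cite{ALO}.

We prove \eqref{eq:ulc} for the characteristic polynomial of every matroid. We
are not aware of an earlier proof, even for chromatic polynomials of graphs. In
fact we obtain the additive inequality
\begin{equation}\label{eq:add}
 k\,\frac{a_k}{a_{k-1}}\ge(k+1)\,\frac{a_{k+1}}{a_k}+1 .
\end{equation}
If a positive sequence satisfies \eqref{eq:add} for all $k$ and $a_1\le ma_0$,
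then $ka_k/a_{k-1}\le m-k+1$, and \eqref{eq:ulc} follows.

The argument has two steps. Section~\ref{sec:mink} proves an analogue of
Minkowski's quadratic inequality for the lattice of flats. Its statement amounts
to a degree-one Hodge--Riemann relation of \cite{AHK}, and we prove it directly
by the Bochner method of Shenfeld and van Handel \cite{SvH}, which also underlies
\cite{ChanPak}. Section~\ref{sec:refined} contains the main new step. There the
inequality is applied inside every flat of rank $k+1$ of a random restriction of
the matroid, and the results are added up by a discrete Bochner argument, in the
spirit of those used for particle systems in \cite{BCDP}. No Hodge theory is
used.

\begin{theorem}[Ultra-log-concavity of characteristic polynomials]
\label{thm:main}
Let $M$ be a simple matroid of rank $r$ on $m$ elements, and let $1\le k\le r-1$.
Then $(w_j)$ satisfies \eqref{eq:ulc} and \eqref{eq:add}. Equality holds in
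either of them if and only if $M$ has no circuit with at most $k+2$ elements.
Both inequalities also hold for the absolute values of the coefficients of
$\chi_M(t)/(t-1)$, with $r-1$ and $m-1$ in place of $r$ and $m$.
\end{theorem}

\begin{theorem}[Tutte polynomials]\label{thm:tutte}
Let $M$ be a loopless matroid of rank $r$ on $m$ elements, let $0\le y\le1$, and
write $T_M(1+x,y)=\sum_j t_j(y)x^{r-j}$. Then the numbers $t_j(y)$ are positive
and satisfy \eqref{eq:ulc} and \eqref{eq:add} for $1\le k\le r-1$.
\end{theorem}

Since $t_j(0)=w_j$ and $t_j(1)=I_j$, the Heron--Rota--Welsh conjecture and
Mason's conjecture are contained in the two endpoint cases of one statement. For
cones, we obtain the following.

\begin{corollary}[Mean conic intrinsic volumes]\label{cor:cones}
Let $C$ be a uniformly random chamber of an arrangement of $m\ge1$ distinct
linear hyperplanes in $\R^n$, of rank $r$. Put $\bar v_k=\E\,v_k(C^\circ)$ and
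$\delta=\sum_kk\bar v_k$. Then $(\bar v_j)$ satisfies \eqref{eq:ulc} and
\eqref{eq:add} for $1\le k\le r-1$, and
\begin{equation}\label{eq:mgf}
 \sum_k\bar v_k\,e^{t(k-\delta)}\le\bigl(\cosh(t/2)\bigr)^{2\delta},
 \qquad t\in\R,
\end{equation}
with equality for the coordinate hyperplanes. Moreover, for $\lambda\ge0$:
\begin{enumerate}
\item[(a)] All but a fraction $2e^{-\lambda^2/\delta}$ of the chambers have
statistical dimension within $\lambda$ of $n-\delta$.
\item[(b)] A generic linear subspace of dimension $d\ge1$ meets the interiors of
at most a fraction $e^{-\lambda^2/\delta}$ of the chambers if
$d\le\delta-\lambda$, and of all but such a fraction if $d\ge\delta+\lambda$.
\end{enumerate}
\end{corollary}

By \eqref{eq:mgf}, the distribution $(\bar v_k)$ has variance at most $\delta/2$.
For a single cone of statistical dimension $\delta$, the corresponding bound is
$2\delta$ \cite[Theorem~4.5]{McCoyTropp}.

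\section{Preliminaries}

Let $M$ be a finite loopless matroid with rank function $\rk$ and closure
operator $\cl$; see \cite{Oxley} for the basic notions. For a subset $A$ of the
ground set, $M|A$ denotes the restriction to $A$. We write $B\lessdot A$ if $B$
is a hyperplane of $M|A$, that is, if $B=A\cap\cl B$ and $\rk B=\rk A-1$. Among
flats of $M$ this is the usual covering relation. We use two standard facts
repeatedly. The flats covering a flat $F$ partition the complement of $F$. Any
two independent sets of the same size are joined by a sequence of single-element
exchanges through independent sets.

The \emph{M\"obius invariant} of $A$ is
\begin{equation}\label{eq:mu}
 \mu(A)=\sum_{B\subseteq A,\ \rk B=\rk A}(-1)^{|B|-\rk A}.
\end{equation}
It is the absolute value of the M\"obius function between the bottom and the top
of the lattice of flats of $M|A$. One has $\mu(A)>0$, and Weisner's theorem gives
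\begin{equation}\label{eq:weisner}
 \mu(A)=\sum_{B\lessdot A,\ e\notin B}\mu(B)\qquad\text{for every }e\in A;
\end{equation}
see \cite[Lecture~3]{Stanley}. The coefficient $w_k$ of the characteristic
polynomial is the sum of $\mu(F)$ over the flats $F$ of rank $k$. For nonempty
$A$, set
\[
 \tau(A)=\frac1{\mu(A)}\sum_{B\lessdot A}\mu(B).
\]

\begin{lemma}\label{lem:tau}
One has $\tau(A)\le\rk A$, and $\tau(A)>1$ if $\rk A\ge2$. If $M$ is simple and
$A$ is dependent, then $\tau(A)<\rk A$.
\end{lemma}

\begin{proof}
Add \eqref{eq:weisner} over the elements $e$ of a basis $I$ of $A$. This gives
$\mu(A)\rk A=\sum_{B\lessdot A}|I\setminus B|\,\mu(B)$, and $|I\setminus B|\ge1$
for each $B$. If $\rk A\ge2$, some $B\lessdot A$ contains a given element $e$, so
\eqref{eq:weisner} shows that $\tau(A)>1$. If $M$ is simple and
$f\in A\setminus I$, the fundamental circuit of $f$ contains two elements
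$e_1,e_2\in I$. The hyperplane of $M|A$ spanned by
$(I\setminus\{e_1,e_2\})\cup\{f\}$ misses both of them, so the first inequality
is strict.
\end{proof}

We also need an inequality between real numbers. If $u_i=a_i-t$ for
$1\le i\le l$, then
\begin{equation}\label{eq:square}
 (b-t)^2-\sum_iu_i^2\ \ge\ 2\sum_iu_i(b-a_i)-\sum_{i\ne j}u_iu_j ,
\end{equation}
where the last sum is over ordered pairs. Indeed, the difference of the two sides
is $(b-t-\sum_iu_i)^2$.

\section{A Minkowski inequality for the lattice of flats}\label{sec:mink}

In this section $M$ is a loopless matroid of rank $r\ge2$ on $E$. The letters
$G$, $F$ and $H$ denote flats of ranks $r-1$, $r-2$ and $r-3$, respectively. In
the analogy with a polytope, $\mu(E)$ is the volume, the $\mu(G)$ are the areas
of the facets, and the $b_G$ below are support numbers.

\begin{proposition}\label{prop:mink}
For all real numbers $a_F$ and $b_G$,
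\begin{equation}\label{eq:mink}
 \sum_G\mu(G)b_G^2+\sum_F\mu(F)
 \Bigl(a_F^2-\sum_{G\gtrdot F}(a_F-b_G)^2\Bigr)
 \le\frac1{\mu(E)}\Bigl(\sum_G\mu(G)b_G\Bigr)^2 .
\end{equation}
\end{proposition}

We first record the form in which this will be used. Let $A$ be a set of rank at
least two. Assign a number $a_B$ to every hyperplane $B$ of $M|A$, a number $t_K$
to every flat $K$ of $M|A$ of corank two, and a number $b_A$ to $A$. Put
\[
 \Psi(K,A)=(b_A-t_K)^2-\sum_{B:\,K\lessdot B\lessdot A}(a_B-t_K)^2 .
\]
Inequality \eqref{eq:mink} for $M|A$, applied to the numbers $t_K-b_A$ and
$a_B-b_A$, reads
\begin{equation}\label{eq:local}
 \frac1{\mu(A)}\Bigl(\sum_{B\lessdot A}\mu(B)(a_B-b_A)\Bigr)^2
 \ge\sum_{B\lessdot A}\mu(B)(a_B-b_A)^2+\sum_K\mu(K)\Psi(K,A).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:mink}]
Let $n_F\ge2$ be the number of hyperplanes containing $F$, and let
$q_F=a_F^2-\sum_{G\gtrdot F}(a_F-b_G)^2$. This is a strictly concave function of
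$a_F$, and it is largest when
\begin{equation}\label{eq:stat}
 \sum_{G\gtrdot F}(a_F-b_G)=a_F,
 \qquad\text{that is,}\qquad
 a_F=\frac1{n_F-1}\sum_{G\gtrdot F}b_G .
\end{equation}
We may therefore assume \eqref{eq:stat}. Then
\[
 q_F=\frac1{n_F-1}\Bigl(\sum_{G\gtrdot F}b_G\Bigr)^2-\sum_{G\gtrdot F}b_G^2,
\]
and the left side of \eqref{eq:mink} equals $b^{\mathsf T}Qb$ for the symmetric
matrix $Q$ given by
\begin{equation}\label{eq:Q}
 (Qb)_G=\mu(G)b_G+\sum_{F\lessdot G}\mu(F)(a_F-b_G).
\end{equation}
If $r=2$, then $F=\emptyset$, $\mu(F)=\mu(G)=1$ and $\mu(E)=n_F-1$, so
\eqref{eq:mink} is an equality. Let $r\ge3$, and assume the proposition for rank
$r-1$. We claim that for every $e\in E$,
\begin{equation}\label{eq:bochner}
 b^{\mathsf T}Qb\le\sum_{G\not\ni e}\frac{(Qb)_G^2}{\mu(G)} .
\end{equation}

Each $H$ has more than one cover, so we can choose $t_H$ with
$\sum_{F\gtrdot H}(a_F-t_H)=-t_H$. Fix $H$ with $e\notin H$, and write $t=t_H$
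and $u_F=a_F-t$. Any two distinct covers of $H$ lie in exactly one $G$. Hence
\eqref{eq:square} and \eqref{eq:stat} give
\begin{align*}
 \sum_{G\supset H}\Psi(H,G)
 &\ge-2\sum_{F\gtrdot H}u_Fa_F-\Bigl(\sum_{F\gtrdot H}u_F\Bigr)^2
   +\sum_{F\gtrdot H}u_F^2
 =t^2-\sum_{F\gtrdot H}u_F^2 .
\end{align*}
Let $F_0=\cl(H\cup e)$. The hyperplanes containing $H\cup e$ are the covers of
$F_0$, and each cover $F\ne F_0$ of $H$ lies in exactly one of them. Using
\eqref{eq:stat} for $F_0$, we obtain
\begin{align*}
 \sum_{G\gtrdot F_0}\Psi(H,G)
 &=\sum_{G\gtrdot F_0}\bigl((b_G-t)^2-u_{F_0}^2\bigr)-\sum_{F\ne F_0}u_F^2\\
 &=\sum_{G\gtrdot F_0}(b_G-a_{F_0})^2-2u_{F_0}a_{F_0}-\sum_{F\ne F_0}u_F^2 .
\end{align*}
Since $t^2-u_{F_0}^2+2u_{F_0}a_{F_0}=a_{F_0}^2$, subtraction yields
\[
 \sum_{G\supset H,\ e\notin G}\Psi(H,G)\ge q_{F_0}.
\]
Multiply by $\mu(H)$ and add over all $H$ with $e\notin H$. By
\eqref{eq:weisner},
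\begin{equation}\label{eq:psi-sum}
 \sum_{G\not\ni e}\ \sum_{H\subset G}\mu(H)\Psi(H,G)\ge\sum_{F\ni e}\mu(F)q_F .
\end{equation}

Now expand the square of \eqref{eq:Q}. The induction hypothesis gives
\eqref{eq:local} for each $A=G$, and together with \eqref{eq:psi-sum} this shows
that
\begin{multline*}
 \sum_{G\not\ni e}\frac{(Qb)_G^2}{\mu(G)}
 \ge\sum_{G\not\ni e}\mu(G)b_G^2+\sum_{F\ni e}\mu(F)q_F\\
 +\sum_{F\not\ni e}\mu(F)\sum_{G\gtrdot F,\ e\notin G}
 \bigl(2b_G(a_F-b_G)+(a_F-b_G)^2\bigr).
\end{multline*}
For $e\notin F$, the only cover of $F$ omitted from the inner sum is
$G_0=\cl(F\cup e)$. Each summand equals $2a_F(a_F-b_G)-(a_F-b_G)^2$, so by
\eqref{eq:stat} the inner sum is
\[
 2a_Fb_{G_0}+(a_F-b_{G_0})^2-\sum_{G\gtrdot F}(a_F-b_G)^2=q_F+b_{G_0}^2 .
\]
By \eqref{eq:weisner}, the terms $\mu(F)b_{G_0}^2$ add up to
$\sum_{G\ni e}\mu(G)b_G^2$. This proves \eqref{eq:bochner}.

It remains to pass from \eqref{eq:bochner} to \eqref{eq:mink}. For the vector
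$b_G=\mathbf 1_{\{e\notin G\}}$, formula \eqref{eq:stat} gives
$a_F=\mathbf 1_{\{e\notin F\}}$. Then \eqref{eq:Q} and \eqref{eq:weisner} give
$(Qb)_G=\mu(G)$ for all $G$, and $\sum_G\mu(G)b_G=\mu(E)$. Averaging over $e$, we
see that the positive vector $c_G=|E\setminus G|/|E|$ satisfies
\[
 (Qc)_G=\mu(G),\qquad\sum_G\mu(G)c_G=\mu(E).
\]
The operator $(Lb)_G=c_G(Qb)_G/\mu(G)$ is self-adjoint for the inner product
$\langle b,b'\rangle=\sum_G\mu(G)b_Gb'_G/c_G$, and $Lc=c$. Averaging
\eqref{eq:bochner} over $e$ gives $\langle b,Lb\rangle\le\langle Lb,Lb\rangle$.
Thus $L$ has no eigenvalue in $(0,1)$.

The off-diagonal entries of $L$ are nonnegative, and the entry $(G,G')$ is
positive when $G\cap G'$ has rank $r-2$. Exchanges between independent sets of
size $r-1$ show that $L$ is irreducible. By the Perron--Frobenius theorem, applied
to $L$ plus a large multiple of the identity, $1$ is a simple eigenvalue and the
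largest one. All other eigenvalues are therefore nonpositive, and
\[
 b^{\mathsf T}Qb=\langle b,Lb\rangle
 \le\frac{\langle b,c\rangle^2}{\langle c,c\rangle}
 =\frac1{\mu(E)}\Bigl(\sum_G\mu(G)b_G\Bigr)^2. \qedhere
\]
\end{proof}

\section{Refined log-concavity for random restrictions}\label{sec:refined}

We now prove one inequality that contains Theorems~\ref{thm:main}
and~\ref{thm:tutte}. Let $M$ be a loopless matroid of rank $r+1$ on
$E\cup\{\infty\}$, where $|E|=m$ and $\infty\notin E$. Call a set $A\subseteq E$
\emph{affine} if $\infty\notin\cl A$. Let $\cS_j$ be the family of all affine
sets of rank $j$, whether or not they are flats. Given $p\in(0,1]^E$, define
\begin{equation}\label{eq:z}
 z_j=\sum_{A\in\cS_j}(-1)^{|A|-j}\prod_{e\in A}p_e,\qquad 0\le j\le r.
\end{equation}

Let $S\subseteq E$ contain each element $e$ independently with probability $p_e$,
and put
\[
 P_A=\PP(S\cap\cl A=A),\qquad \pi(A)=P_A\,\mu(A).
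\]
Thus $P_A$ is the probability that $A$ is a flat of $M|S$. The right side of
\eqref{eq:z} is the expectation of $\sum(-1)^{|A|-j}$ over the sets $A\in\cS_j$
contained in $S$. Grouping these sets by their closures in $M|S$ and using
\eqref{eq:mu}, we get
\[
 z_j=\sum_{A\in\cS_j}\pi(A)>0 .
\]

Fix $1\le k\le r-1$. In this section $H$, $F$ and $G$ denote members of
$\cS_{k-1}$, $\cS_k$ and $\cS_{k+1}$, respectively. Let $d_H$ be the number of
flats of $M$ that cover $\cl(H\cup\infty)$. That flat has rank $k$ and corank at
least two, so
\begin{equation}\label{eq:d}
 2\le d_H\le m-k+1 .
\end{equation}

\begin{theorem}\label{thm:refined}
With this notation,
\begin{equation}\label{eq:refined}
 z_k^2\ge\Bigl(\sum_H\pi(H)\frac{d_H}{d_H-1}\Bigr)
 \Bigl(\sum_G\pi(G)\frac{\tau(G)}{\tau(G)-1}\Bigr).
\end{equation}
\end{theorem}

The proof needs two combinatorial facts.

\begin{lemma}\label{lem:conn}
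The bipartite graph on $\cS_k\cup\cS_{k+1}$ with edges $F\lessdot G$ is connected.
\end{lemma}

\begin{proof}
Every $G$ has a neighbor. Suppose that $F$ is dependent. The coloops of $M|F$ do
not span $F$, so they lie in some $B\lessdot F$. Choose
$e\notin\cl(F\cup\infty)$. Then $F\cup e$ is affine, both $F$ and $B\cup e$ are
hyperplanes of $M|(F\cup e)$, and $B\cup e$ has more coloops than $F$. Repeating
this step, we reach an independent set.

The independent affine sets are the independent sets of the contraction
$M/\infty$, which has rank $r\ge k+1$. Each such set of size $k$ lies in one of
size $k+1$, and those of size $k+1$ are joined by exchanges.
\end{proof}

For fixed $H$, divide the sets $F\gtrdot H$ into \emph{classes} according to the
flat $\cl(F\cup\infty)$. This flat covers $\cl(H\cup\infty)$, so there are at
most $d_H$ classes.

\begin{lemma}\label{lem:pairs}
Let $F\ne F'$, with $H\lessdot F$ and $H\lessdot F'$, and suppose that $P_H>0$.
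Then the sum of $P_G$ over all $G$ with $F\lessdot G$ and $F'\lessdot G$ equals
$P_FP_{F'}/P_H$ if $F$ and $F'$ lie in different classes. Otherwise it is zero.
\end{lemma}

\begin{proof}
If such a $G$ exists, then $F\cup F'$ spans it. Hence $F\cup F'\cup\infty$ has
rank $k+2$, and the classes differ.

Conversely, suppose that the classes differ. Then $F\cup F'\cup\infty$ has rank
at least $k+2$, while $\rk(F\cup F')\le k+1$. Thus $X=\cl(F\cup F')$ is affine of
rank $k+1$, and $\cl F\cap\cl F'=\cl H$. The sets $G$ in question are the subsets
of $X$ with $G\cap\cl F=F$ and $G\cap\cl F'=F'$, and $P_G=\PP(S\cap X=G)$. The
sum is therefore the probability that $S\cap\cl F=F$ and $S\cap\cl F'=F'$. Both
events prescribe $S\cap\cl H=H$, and apart from this they concern disjoint sets
of elements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:refined}]
Both sides of \eqref{eq:refined} are polynomials in $p$. We may therefore assume
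that $0<p_e<1$ for all $e$, so that every $P_A$ is positive. Put
\[
 W=\sum_H\pi(H)\frac{d_H}{d_H-1},\qquad
 \cE(a,b)=\sum_{F\lessdot G}P_G\,\mu(F)(a_F-b_G)^2 .
\]
We shall prove that for all real numbers $a_F$ and $b_G$,
\begin{equation}\label{eq:poincare}
 \sum_G\pi(G)b_G^2\le\cE(a,b)+\frac1W\Bigl(\sum_F\pi(F)a_F\Bigr)^2 .
\end{equation}

By Lemma~\ref{lem:conn}, the right side is a positive definite quadratic form.
Let $\theta>0$ be its minimum subject to $\sum_G\pi(G)b_G^2=1$, let $(a,b)$ be a
minimizer, and set $s=W^{-1}\sum_F\pi(F)a_F$. Then $\theta=\cE(a,b)+Ws^2$, and
the Lagrange equations are
\begin{align}
 \sum_{G\gtrdot F}P_G(b_G-a_F)&=sP_F &&\text{for every }F,\label{eq:EL1}\\
 \sum_{F\lessdot G}\mu(F)(b_G-a_F)&=\theta\mu(G)b_G &&\text{for every }G.
 \label{eq:EL2}
\end{align}
For each $H$, choose $t_H$ so that
\begin{equation}\label{eq:U}
 U_H:=\sum_{F\gtrdot H}\frac{P_F}{P_H}(a_F-t_H)=\frac{s\,d_H}{d_H-1}.
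\end{equation}
This is possible because $U_H$ is a nonconstant affine function of $t_H$. Apply
\eqref{eq:local} to each $A=G$, multiply by $P_G$, and add. By \eqref{eq:EL2},
\begin{equation}\label{eq:theta}
 \theta^2\ge\cE(a,b)+\sum_H\mu(H)\sum_{G>H}P_G\Psi(H,G),
\end{equation}
where $G>H$ means that $H$ is a flat of $M|G$.

Fix $H$ and write $u_F=a_F-t_H$. We bound $\Psi(H,G)$ from below by
\eqref{eq:square} and treat the two resulting terms in turn. By \eqref{eq:EL1},
the first contributes
\[
 2\sum_{F\gtrdot H}u_F\sum_{G\gtrdot F}P_G(b_G-a_F)=2sP_HU_H .
\]
For the second, let $x_i$ be the sum of $P_Fu_F/P_H$ over the $i$th class, so
that $\sum_ix_i=U_H$. Lemma~\ref{lem:pairs} and the Cauchy--Schwarz inequality
give
\[
 \sum_{G>H}P_G\sum_{\substack{F\ne F'\\ H\lessdot F,F'\lessdot G}}u_Fu_{F'}
 =P_H\sum_{i\ne j}x_ix_j\le P_H\Bigl(1-\frac1{d_H}\Bigr)U_H^2 .
\]
With the choice \eqref{eq:U}, it follows that
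\[
 \sum_{G>H}P_G\Psi(H,G)\ge
 P_H\Bigl(2sU_H-\frac{d_H-1}{d_H}U_H^2\Bigr)=P_H\,\frac{s^2d_H}{d_H-1}.
\]
Substitution in \eqref{eq:theta} gives $\theta^2\ge\cE(a,b)+Ws^2=\theta$. Hence
$\theta\ge1$, which is \eqref{eq:poincare}.

Finally, take $a_F=1$ and $b_G=\tau(G)/(\tau(G)-1)$ in \eqref{eq:poincare}. This
is allowed by Lemma~\ref{lem:tau}. We get
\[
 \frac{z_k^2}{W}\ge\sum_G\pi(G)\bigl(b_G^2-\tau(G)(1-b_G)^2\bigr)
 =\sum_G\pi(G)\frac{\tau(G)}{\tau(G)-1}. \qedhere
\]
\end{proof}

\section{Ultra-log-concavity and its limits}

We keep the notation of Section~\ref{sec:refined} for the next statement.

\begin{proposition}\label{prop:z}
The sequence $(z_j)$ satisfies \eqref{eq:ulc}. With $p_*=\min_ep_e$, it also
satisfies
\begin{equation}\label{eq:z-add}
 k\,\frac{z_k}{z_{k-1}}\ge(k+1)\,\frac{z_{k+1}}{z_k}+p_* .
\end{equation}
Both inequalities are strict if $\tau(G)<k+1$ for some $G\in\cS_{k+1}$ with
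$\pi(G)>0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:tau}, the second factor in \eqref{eq:refined} is at least
$(1+1/k)z_{k+1}$, with strict inequality under the last hypothesis. By
\eqref{eq:d}, the first factor $W$ is at least $(1+1/(m-k))z_{k-1}$. This proves
\eqref{eq:ulc}.

To prove \eqref{eq:z-add}, fix $H$ and choose an element
$e_Y\in Y\setminus\cl(H\cup\infty)$ in each of the $d_H$ flats $Y$ covering
$\cl(H\cup\infty)$. With probability $P_Hp_{e_Y}$, the set $H$ is a flat of $M|S$
and $e_Y\in S$. In that case $S\cap\cl(H\cup e_Y)$ is an affine flat of $M|S$
that covers $H$ and lies in the class of $Y$. Therefore
$\sum_{F\gtrdot H}P_F\ge p_*d_HP_H$, and by Lemma~\ref{lem:tau},
\[
 p_*\sum_H\pi(H)d_H\le\sum_{H\lessdot F}P_F\,\mu(H)
 =\sum_F\pi(F)\tau(F)\le kz_k .
\]
Put $R_j=jz_j/z_{j-1}$. The mean of $d_H$ under the weights $\pi(H)/z_{k-1}$ thus
lies in $[2,R_k/p_*]$. Since $d/(d-1)$ is convex and decreasing for $d>1$,
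Jensen's inequality gives $W\ge z_{k-1}R_k/(R_k-p_*)$. Now \eqref{eq:refined}
yields $R_k\ge R_{k+1}R_k/(R_k-p_*)$, which is \eqref{eq:z-add}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tutte}]
Add a coloop $\infty$ to $M$, so that every subset of the original ground set is
affine. By the definition of the Tutte polynomial,
$t_j(y)=\sum_{\rk A=j}(y-1)^{|A|-j}$. For $0\le y<1$, take $p_e=1-y$ for all $e$.
Then $z_j=(1-y)^jt_j(y)$, and Proposition~\ref{prop:z} gives both inequalities.
Since $t_j(1)=I_j>0$, the case $y=1$ follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequalities for $(w_j)$ are the case $y=0$ of Theorem~\ref{thm:tutte}. If
$M$ has no circuit of size at most $k+2$, then $w_j=\binom mj$ for $j\le k+1$,
and both are equalities. Otherwise some flat $G$ of rank $k+1$ is dependent. Then
$\tau(G)<k+1$ by Lemma~\ref{lem:tau}, and $\pi(G)=\mu(G)>0$ when all $p_e=1$. By
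Proposition~\ref{prop:z}, both inequalities are strict.

For the last assertion, let $\infty$ be any element of $M$ itself and take all
$p_e=1$. Then $z_j$ is the sum of $\mu(F)$ over the flats of rank $j$ that avoid
$\infty$. By \eqref{eq:weisner}, $w_j=z_j+z_{j-1}$, with $z_{-1}=z_r=0$. Hence
$\chi_M(t)/(t-1)=\sum_j(-1)^jz_jt^{r-1-j}$, and Proposition~\ref{prop:z} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cones}]
The matroid of the arrangement is simple. Put $Z(s)=\sum_kw_ks^k$. By
\eqref{eq:KS}, there are $Z(1)$ chambers and $\bar v_k=w_k/Z(1)$. The first
assertion therefore follows from Theorem~\ref{thm:main}.

Set $w_{r+1}=0$ and $\phi_k=k+(k+1)w_{k+1}/w_k$ for $0\le k\le r$. Inequality
\eqref{eq:add} says that $\phi_{k-1}\ge\phi_k$ for $1\le k\le r-1$. The same holds
for $k=r$, because $w_{r-1}\le rw_r$ by Lemma~\ref{lem:tau}. For $s>0$,
\[
 \frac{(1+s)Z'(s)}{Z(s)}=\frac{\sum_k\phi_kw_ks^k}{\sum_kw_ks^k}.
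\]
The derivative of this expression with respect to $\log s$ is the covariance of
$k$ and $\phi_k$ under the weights $w_ks^k/Z(s)$, and so is nonpositive. Thus
$\log Z(s)$ is a concave function of $\log(1+s)$, with slope $2\delta$ at $s=1$.
Comparison with the tangent line gives $Z(s)/Z(1)\le((1+s)/2)^{2\delta}$, which
is \eqref{eq:mgf} with $s=e^t$. For the coordinate hyperplanes, $Z(s)=(1+s)^n$
and equality holds.

Let $V$ have distribution $(\bar v_k)$. The right side of \eqref{eq:mgf} is at
most $e^{\delta t^2/4}$, so Markov's inequality gives
\begin{equation}\label{eq:tail}
 \PP(V\ge\delta+\lambda)\le e^{-\lambda^2/\delta},\qquad
 \PP(V\le\delta-\lambda)\le e^{-\lambda^2/\delta}.
\end{equation}
By Jensen's inequality, the statistical dimension of $C^\circ$ satisfies the same
bound on its moment generating function, and hence the same tail bounds. The
statistical dimensions of $C$ and $C^\circ$ add up to $n$, which proves (a).

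For (b), let $d\le r$. The arrangement induced on a generic $d$-dimensional
subspace has as its matroid the truncation of $M$ to rank $d$. Its chambers
correspond to the chambers whose interiors the subspace meets. By \eqref{eq:KS}
applied to the induced arrangement, their number is $w_0+\cdots+w_{d-1}+w'$,
where $w'$ is the M\"obius invariant of the truncation. Two applications of
\eqref{eq:weisner}, with any element $e$, show that
\[
 w'=\sum_{\rk F=d-1,\ e\notin F}\mu(F)=\sum_{\rk G=d,\ e\in G}\mu(G)\le w_d ,
\]
where the sums are over flats of $M$. The fraction of chambers met thus lies
between $\PP(V\le d-1)$ and $\PP(V\le d)$. This remains true for $d>r$, when all
chambers are met. Now use \eqref{eq:tail}.
\end{proof}

\medskip
\noindent\emph{Limits of the inequalities.}
The average in Corollary~\ref{cor:cones} cannot be dropped, by the polyhedral
examples of Fu and Wang \cite{FuWang}. Nor can the order $m$ be replaced by the
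dimension. For $m>n\ge3$ generic hyperplanes in $\R^n$, one has $w_j=\binom mj$
for $j<n$, so \eqref{eq:ulc} is an equality for $k\le n-2$.

Theorem~\ref{thm:tutte} does not extend to any $y>1$. The uniform matroid of rank
two on three elements has $T_M(1+x,y)=x^2+3x+(2+y)$, and for $k=1$ each of
\eqref{eq:ulc} and \eqref{eq:add} is equivalent to $y\le1$.

Finally, Theorem~\ref{thm:refined} has equality cases beyond those of
Theorem~\ref{thm:main}. Take a projective geometry of rank $r$ over
$\mathbb F_q$, add a coloop $\infty$, and let all $p_e=1$. With
$[j]=1+q+\cdots+q^{j-1}$, one has $d_H=[r-k+1]$, $\tau(G)=q^{-k}[k+1]$ for flats
$G$, and $z_j/z_{j-1}=q^{j-1}[r-j+1]/[j]$. Both sides of \eqref{eq:refined} then
equal
\[
 \frac{[r-k+1]}{q\,[r-k]}\cdot\frac{[k+1]}{[k]}\,z_{k-1}z_{k+1}.
\]

\end{document}
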